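# Parabolic measure is absolutely continuous on almost every boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elliptic and parabolic measure can be singular when the coefficients are merely bounded and measurable. We show that this is exceptional. For every real uniformly parabolic operator in divergence form, the parabolic measure of almost every vertical translate of a regular Lip(1,1/2) graph is mutually absolutely continuous with surface measure. The Poisson kernels satisfy a reverse Hölder inequality on average. The proof rests on a Carleson estimate saying that every coefficient field homogenizes at most locations and scales. As applications, we solve the $L^p$ Dirichlet and regularity problems for nonsymmetric, time-dependent coefficients that are periodic only in the transverse direction. We also solve, in Lipschitz graph cylinders, the $L^2$ Neumann and regularity problems left open by Castro and Strömqvist.

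## 1. Results

Write $z=(X,t)$, $X=(x,\lambda)\in\mathbb R^n\times\mathbb R$ with $n\ge1$, and $y=(x,t)$. The operators $\nabla$ and div act in $X$, and $e$ is the unit vector in the $\lambda$ direction. We consider
$$H=\partial_t-\operatorname{div}(A\nabla),\qquad A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\quad |A\xi|\le\Lambda|\xi|, \tag{1.1}$$
where $A$ is real and measurable on $\mathbb R^{n+2}$, and not necessarily symmetric.

Distances are taken in the metric $\max(|X-X'|_\infty,|t-t'|^{1/2})$. Its balls are the *cubes* $Q_r(z)\subset\mathbb R^{n+2}$ and $\Delta_r(y)\subset\mathbb R^{n+1}$. We write $\langle g\rangle_E$ for the mean of $g$ over $E$, and $\|g\|_E=\langle|g|^2\rangle_E^{1/2}$.

Let $\varphi(y)$ be $L$-Lipschitz in this metric, with $L\ge1$. Put $\beta(y,r)=r^{-1}\inf_\ell\|\varphi-\ell\|_{\Delta_r(y)}$, where $\ell$ runs over affine functions of $x$ alone. We assume that
$$\int_0^R\!\!\int_{\Delta_R}\beta(y,r)^2\,dy\,\frac{dr}r\le L^2|\Delta_R|\quad\text{for every cube }\Delta_R. \tag{1.2}$$
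These are the regular Lip(1,1/2) graphs of Lewis and Murray [LM]. By Dorronsoro's theorem they include all time-independent Lipschitz graphs. Set
$$\delta(z)=\lambda-\varphi(y),\qquad \Omega_s=\{\delta>s\},\qquad \Omega=\Omega_0 .$$
Let $\omega_s^z$ be the parabolic measure of $\Omega_s$ with pole $z$, regarded as a measure in $y$, and let $\omega^z=\omega_0^z$.

### What was known

The measure $\omega^z$ can be singular with respect to $dy$, as in the examples of Caffarelli–Fabes–Kenig [CFK] and Modica–Mortola. The main positive results assume one of three kinds of structure.

* **Carleson control of the oscillation of $A$.** See Kenig–Pipher [KP2] and Hofmann–Lewis [HL].
* **Independence of $\lambda$.** After [JK, KKPT], Hofmann–Kenig–Mayboroda–Pipher [HKMP] treated nonsymmetric elliptic operators. Auscher–Egert–Nyström [AEN1] treated parabolic operators above time-independent graphs, and Dindoš–Pipher–Ulmer [DPU] solved the corresponding regularity problem. These proofs use the solution of the Kato square root problem.
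* **Periodicity in $\lambda$.** Dahlberg and Kenig–Shen [KS] treated symmetric elliptic operators. Castro–Strömqvist [CS] solved the parabolic $L^2$ Dirichlet problem for symmetric time-independent $A$, and posed the Neumann and regularity problems. Nyström [N2] recently treated the Dirichlet problem for time-dependent and nonsymmetric $A$, assuming periodicity in *all* spatial variables. He notes that his argument does not cover transverse periodicity alone, and he does not address the Neumann and regularity problems.

### What is new

The main theorem assumes no structure on $A$.

**Theorem A.** *Let $A$ satisfy (1.1), and let $\varphi$ be as above.*

1. *For almost every $s\in\mathbb R$ and every $z\in\Omega_s$, the measure $\omega_s^z$ is mutually absolutely continuous with Lebesgue measure on $\{t<t(z)\}$.*
2. *Write $d\omega_s^z=k^z(y,s)\,dy$. There are $q>1$ and $C$, depending only on $n,\Lambda,L$, such that*
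$$\langle (k^z)^q\rangle_{\Delta\times I}^{1/q}\le C\langle k^z\rangle_{2\Delta\times2I}$$
*whenever $\Delta$ has radius $r$, $I=(s_0-r,s_0+r)$ and $z\in\Omega_{s_0+2r}$.*

If $A$ and $\varphi$ do not depend on $t$, elliptic measure is the projection of parabolic measure. Hence the elliptic measure of any real uniformly elliptic divergence form operator is mutually absolutely continuous with surface measure on almost every vertical translate of a Lipschitz graph. If $A$ is independent of $\lambda$, all levels $s$ are equivalent, and we recover the absolute continuity theorems of [HKMP, AEN1] without using the Kato problem.

The statement is sharp in three respects. The exceptional set of levels can be nonempty [CFK]. The exponent $q$ must depend on $\Lambda$, even for symmetric $A$ [KKPT, N3]. Condition (1.2) cannot be dropped, even for the heat equation [KW].

For a prescribed boundary we use the hypothesis
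$$A(x,\lambda+1,t)=A(x,\lambda,t),\qquad |A(x,\lambda,t)-A(x,\lambda',t)|\le\theta(|\lambda-\lambda'|),\qquad\int_0^1\theta(\rho)^2\frac{d\rho}\rho<\infty, \tag{P}$$
where $\theta$ is nondecreasing. Nothing is assumed in the variables $(x,t)$.

Let $T(\Delta_r)=\{z:y\in\Delta_r,\ 0<\delta<r\}$ and $W(y_0,r)=\{z:y\in\Delta_r(y_0),\ r<\delta<2r\}$. Define
$$N_*u(y)=\sup_{r>0}\sup_{W(y,r)}|u|,\qquad \widetilde N g(y)=\sup_{r>0}\|g\|_{W(y,r)},\qquad \|f\|_{1,p}=\|\nabla_xf\|_p+\|D_t^{1/2}f\|_p .$$

**Theorem B.** *Assume (1.1), (1.2) and (P). Then $d\omega^z=k^z\,dy$, and for some $q>1$,*
$$\langle(k^z)^q\rangle_\Delta^{1/q}\le C\langle k^z\rangle_{2\Delta}\qquad\text{for all }\Delta\text{ and }z\in\Omega\setminus T(2\Delta). \tag{1.3}$$
*For $q'<p<\infty$, the solution $u(z)=\int f\,d\omega^z$ satisfies $\|N_*u\|_p\le C\|f\|_p$.*

**Theorem C.** *Assume in addition that $\varphi$ is independent of $t$.*

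1. *For some $q>1$ and all $1<p<q$, the energy solution with Dirichlet data $f\in C_c^\infty$ satisfies $\|\widetilde N\nabla u\|_p\le C\|f\|_{1,p}$.*
2. *If $A$ is symmetric and independent of $t$, this also holds for $p=2$. Moreover, the energy solution with Neumann data $g\in C_c^\infty$ satisfies $\|\widetilde N\nabla u\|_2\le C\|g\|_2$.*

The constants in Theorems B and C depend only on $n,\Lambda,L,\theta,p$. By scaling, the estimates hold for $A(X/\varepsilon,t/\varepsilon^2)$ uniformly in $\varepsilon>0$.

### Method

Section 3 introduces a number $\alpha(Q)$ that measures how far the flux $A\nabla u$ of solutions is, in a weak sense, from a constant matrix times $\nabla u$. We prove that $\alpha^2$ satisfies a Carleson packing estimate for every $A$. The argument is a deterministic version of the subadditivity method of stochastic homogenization [AKM, ABM]. By Fubini's theorem, $\alpha$ is then square summable along most boundaries.

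Section 4 converts this summability into a lower bound for parabolic measure, by applying the integration by parts of [KP2] to $\log u$. Sections 5–7 prove the three theorems.

## 2. Standard facts

We use the following classical facts; see [Li, Ch. VI] and [HL]. The exponent $\gamma\in(0,1)$ is fixed and depends only on $n,\Lambda,L$.

**(S1)** Solutions of $Hu=0$ satisfy the interior $C^\gamma$ estimate. Nonnegative solutions satisfy Moser's Harnack inequality, which can be chained forward in time inside $\Omega_s$.

**(S2)** If a solution in $\Omega_s\cap Q_r(z_0)$, with $z_0\in\partial\Omega_s$, vanishes continuously on $\partial\Omega_s\cap Q_r(z_0)$, then
$$|u(z)|\le C(\operatorname{dist}(z,z_0)/r)^\gamma\sup|u|.$$
Bounded continuous boundary data have a unique bounded continuous solution. It is represented by the probability measures $\omega_s^z$, which are supported in $\{t\le t(z)\}$.

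In particular, for $f\in C_c(\mathbb R^{n+1})$ the solutions $\int f\,d\omega_s^z$ attain their data uniformly in $s$. By the maximum principle they depend continuously on $s$, uniformly in $z$. Uniqueness also gives
$$\omega_s^z=\int_{\partial\Omega_{s'}}\omega_s^{w}\,d\omega_{s'}^z(w)\qquad(s<s'<\delta(z)). \tag{2.1}$$

**(S3)** If $U$ is bounded and open and $g\in L^2(U)$, there is a weak solution of $Hw=\operatorname{div}g$ in $U$ with $\|\nabla w\|_{L^2(U)}\le\Lambda\|g\|_{L^2(U)}$. This is J.-L. Lions' version of the Lax–Milgram lemma, since $\langle H\phi,\phi\rangle\ge\Lambda^{-1}\|\nabla\phi\|_2^2$ for $\phi\in C_c^\infty(U)$.

**(S4)** Let $u_\xi$ be the solution in a cube $Q$ with data $\xi\cdot X$ on the parabolic boundary. Testing with $u_\xi-\xi\cdot X$ gives
$$\langle\nabla u_\xi\rangle_Q=\xi,\qquad\|\nabla u_\xi\|_Q\le\Lambda^2|\xi|,\qquad\langle A\nabla u_\xi\rangle_Q\cdot\xi\ge\Lambda^{-1}|\xi|^2 .$$

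We write $\mathcal M$ for the uncentered maximal operator over cubes.

## 3. Every equation homogenizes at most scales

Let $Q$ be a cube of radius $r$ and $B$ a constant matrix. Define $\alpha(Q,B)$ as the least constant such that
$$\Big|\int h\,(A-B)\nabla u\Big|\le\alpha(Q,B)\;r^\gamma[h]_{C^\gamma}\,|Q|^{1/2}\,\|\nabla u\|_{L^2(U)}$$
whenever $U\subset Q$ is open, $Hu=0$ in $U$, and $h\ge0$ has compact support in $U$. Put $\alpha(Q)=\inf_B\alpha(Q,B)$.

Clearly $\alpha(Q)\le\Lambda$ and $|\alpha(Q,B)-\alpha(Q,B')|\le|B-B'|$. Since we may take $U\Subset Q$, the function $\alpha(Q_r(z),B)$ is lower semicontinuous in $(z,r)$. Hence $\alpha(Q_r(z))$ is Borel.

**Lemma 1.** *Let $Q'\subset Q$ be cubes whose radii have ratio at least $\vartheta>0$.*

*(a) $\alpha(Q',B)\le C_\vartheta\,\alpha(Q,B)$.*

*(b) There are matrices $\bar A_Q$ with $\bar A_Q\xi\cdot\xi\ge|\xi|^2/(2\Lambda)$ and $|\bar A_Q|\le2\Lambda^3$ such that*
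$$|\bar A_{Q'}-\bar A_Q|+\alpha(Q',\bar A_Q)\le C_\vartheta\,\alpha(Q).$$

*(c) If $A'$ also satisfies (1.1), then $\alpha_{A'}(Q)\le C\alpha_A(Q)+C\|A-A'\|_{L^\infty(Q)}$.*

*Proof.* Part (a) is immediate from the definition.

For (b), rescale a fixed cutoff to obtain $h\in C_c^\infty(Q)$ with $0\le h\le1$ and $\|1-h\|_Q$ small in terms of $\Lambda$. Put $G\xi=\langle h\nabla u_\xi\rangle_Q$ and $K\xi=\langle hA\nabla u_\xi\rangle_Q$. By (S4), $G$ is close to the identity and $\bar A_Q:=KG^{-1}$ has the stated bounds. Since
$$(\bar A_Q-B)G\xi=\langle h(A-B)\nabla u_\xi\rangle_Q,$$
we have $|\bar A_Q-B|\le C\alpha(Q,B)$ for every $B$. It follows that $\alpha(Q,\bar A_Q)\le C\alpha(Q)$. Now use (a), and apply the preceding inequality in $Q'$ with $B=\bar A_Q$.

For (c), let $u'$ be an $A'$-solution in $U$. By (S3), $u'=u+w$, where $u$ is an $A$-solution and $\|\nabla w\|_2\le\Lambda\|A-A'\|_\infty\|\nabla u'\|_2$. Use the definition with $B=\bar A_Q$. ∎

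**Theorem 2 (packing).** *For every $A$ satisfying (1.1) and every cube $Q_R$,*
$$\int_0^R\!\!\int_{Q_R}\alpha(Q_r(z))^2\,dz\,\frac{dr}r\le C|Q_R|.$$

*Proof.* We may take $Q_R=Q_1(0)$. Only the values of $A$ in $Q_2(0)$ matter, so we extend these periodically. Let $\mathbb E$ denote the average over $z\in Q_2(0)$; it is translation invariant on periodic functions. Put $Q^k=Q_{3^{-k}}(z)$. By Lemma 1(a), it suffices to prove
$$\sum_{k\ge0}\mathbb E\,\alpha(Q^k)^2\le C.$$

Let $\mathcal D_m(Q)$ be the partition of $Q$ into cubes whose radius is $3^{-m}$ times that of $Q$. Let $V(Q)\subset L^2(Q;\mathbb R^{n+1})$ be the space of square integrable gradients of solutions in $Q$. This space is closed. Indeed, Poincaré's inequality controls a solution modulo a weighted spatial mean, and the equation controls the time derivative of that mean. Let $\Pi_Q$ be the orthogonal projection onto $V(Q)$.

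All quantities built from these projections below are continuous in $z$. To see this, suppose $A_i\to A$ in measure. Weak limits of elements of $V_{A_i}(Q)$ lie in $V_A(Q)$, and by (S3) every element of $V_A(Q)$ is a strong limit of such elements. Hence the projections converge strongly.

*Step 1: two telescoping sums.* For a bounded vector field $F$, put $j(Q)=\|\Pi_QF\|_Q^2\le\|F\|_\infty^2$. Write avg for the average over $P\in\mathcal D_1(Q)$. Solutions restrict to solutions, so $V(Q)\subset\bigoplus_PV(P)$. By Pythagoras' theorem,
$$\operatorname{avg}\|\Pi_PF-\Pi_QF\|_P^2=\operatorname{avg}j(P)-j(Q).$$
In particular $\operatorname{avg}j(P)\ge j(Q)\ge0$, and therefore
$$\operatorname{avg}|j(P)-j(Q)|^2\le\operatorname{avg}j(P)^2-j(Q)^2 .$$
Take $Q=Q^k$. Let $\tau_k^2$ be the expectation of the sum of the two left sides, summed over the fields $F=e_i\pm e_l$ and $F=A^Te_i\pm e_l$. By translation invariance, the expectations of the right sides telescope in $k$. Thus
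$$\sum_{k\ge0}\tau_k^2\le C. \tag{3.1}$$
Write $\tau_{k,m}=\tau_k+\dots+\tau_{k+m-1}$.

*Step 2: the effective matrix.* Define $G_Q\xi=\langle\Pi_Q\xi\rangle_Q$ and $K_Q\xi=\langle\Pi_Q(A^T\xi)\rangle_Q$. Pairing $\xi$ with $\nabla u_\xi$ and using (S4), we get
$$G_Q\xi\cdot\xi=\|\Pi_Q\xi\|_Q^2\ge\Lambda^{-4}|\xi|^2.$$
Define $B_Q$ by $B_Q^T=G_Q^{-1}K_Q$, so that $|B_Q|\le C$. Let $W_Q$ be the matrix field with columns $\Pi_Q\big((A-B_Q)^Te_i\big)$, measured in the Hilbert–Schmidt norm. Then
$$\langle W_Q\rangle_Q=0,\qquad|\langle(A-B_Q)\nabla u\rangle_Q|\le\|W_Q\|_Q\|\nabla u\|_Q\quad\text{for }\nabla u\in V(Q). \tag{3.2}$$

By polarization, the entries of $G_Q$ and $K_Q$ are linear combinations of the quantities $j(Q)$ of Step 1. So Step 1 controls $B_P-B_Q$ for $P\in\mathcal D_1(Q)$. It then also controls
$$W_P-W_Q=(\Pi_P-\Pi_Q)(A-B_Q)^T+\Pi_P(B_Q-B_P)^T\quad\text{on }P.$$
Summing over $m$ generations by the triangle inequality, we obtain
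$$\mathbb E\operatorname*{avg}_{P\in\mathcal D_m(Q^k)}\Big(|B_P-B_{Q^k}|^2+\|W_P-W_{Q^k}\|_P^2\Big)\le C\tau_{k,m}^2 . \tag{3.3}$$

*Step 3: the fields $W_Q$ are square summable.* We claim that for some $m=m(n,\Lambda)$, every $\nabla w\in V(Q)$ satisfies
$$\|\nabla w\|_{\frac13Q}\le\tfrac12\|\nabla w\|_Q+m\Big(\operatorname*{avg}_{P\in\mathcal D_m(Q)}|\langle\nabla w\rangle_P|^2\Big)^{1/2}. \tag{3.4}$$

Suppose not, and take $Q=Q_1(0)$. Then there are solutions $w_m$, for coefficients $A_m$ satisfying (1.1), with $\|\nabla w_m\|_Q=1$, $\|\nabla w_m\|_{\frac13Q}>\frac12$ and $\nabla w_m\rightharpoonup0$. Let $\chi(X)$ be a cutoff supported in the spatial section of $Q$ and equal to one on that of $\frac13Q$. Set
$$\tilde w_m=w_m-\frac{\int w_m\chi^2\,dX}{\int\chi^2\,dX}.$$
These functions are bounded in $L^2_tH^1_X$, and their time derivatives are bounded in $L_t^2H_X^{-1}$. Any weak limit has zero gradient and zero weighted mean. By the Aubin–Lions lemma, $\tilde w_m\to0$ in $L^2(Q)$.

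Test the equation with $\tilde w_m\chi^2$ times a cutoff in time. The time derivative of the mean drops out, because $\int\tilde w_m\chi^2dX=0$. We get $\|\nabla w_m\|_{\frac13Q}\le C\|\tilde w_m\|_Q\to0$. This contradiction proves (3.4).

Put $\rho_k^2=\mathbb E\|W_{Q^k}\|_{Q^k}^2$. Apply (3.4) to the columns of $W_{Q^k}$. Note that $\frac13Q^k=Q^{k+1}$ belongs to $\mathcal D_1(Q^k)$, and that $\langle W_{Q^k}\rangle_P=\langle W_{Q^k}-W_P\rangle_P$ by (3.2). Hence (3.3) gives
$$\rho_{k+1}\le\tfrac12\rho_k+C\tau_{k,m}.$$
Since $\rho_0\le C$, (3.1) yields $\sum_k\rho_k^2\le C$.

*Step 4: conclusion.* Let $h,u,U$ be as in the definition of $\alpha(Q,B_Q)$, with $r^\gamma[h]_{C^\gamma}\le1$. For each $m\ge0$, let $h_m$ equal $\inf_Ph$ on each $P\in\mathcal D_m(Q)$. Then $h_0=0$ and $h=\sum_{m\ge1}(h_m-h_{m-1})$ almost everywhere.

The $m$th term is at most $C3^{-m\gamma}$ and is constant on each $P\in\mathcal D_m(Q)$. It vanishes on $P$ unless $P\subset U$. Applying (3.2) on these cubes and using Cauchy–Schwarz, we find
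$$\alpha(Q)\le C\sum_{m\ge1}3^{-m\gamma}\Big(\operatorname*{avg}_{P\in\mathcal D_m(Q)}\big(\|W_P\|_P^2+|B_P-B_Q|^2\big)\Big)^{1/2}.$$
Consequently
$$\big(\mathbb E\,\alpha(Q^k)^2\big)^{1/2}\le C\sum_{m\ge1}3^{-m\gamma}(\rho_{k+m}+\tau_{k,m}).$$
The $\ell^2$ norm in $k$ of the right side is at most $C\sum_m m3^{-m\gamma}$. ∎

## 4. A lower bound for parabolic measure

If $u>0$ is a solution, then $v=\log u$ satisfies
$$Hv=A\nabla v\cdot\nabla v. \tag{4.1}$$

**Lemma 3.** *Let $Q$ have radius $r$, let $u>0$ be a solution in $2Q$, and put $v=\log u$. Let $|B|\le2\Lambda^3$, and let $\eta\ge0$ be $r^{-1}$-Lipschitz with compact support in $Q$. Then for every $\varepsilon>0$,*
$$\Big|\int\eta(A-B)\nabla v\Big|\le\varepsilon r\int_{2Q}|\nabla v|^2+C_\varepsilon\,\alpha(Q,B)^2\,\frac{|Q|}r .$$

*Proof.* Take $r=1$ and put $D=\|\nabla v\|_{L^2(2Q)}$. The left side is at most $C_0D$, so we may assume $D\le C_0/\varepsilon$.

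By (4.1), a smoothly weighted spatial mean of $v$ has total variation in time at most $C(D+D^2)$. After multiplying $u$ by a constant, Poincaré's inequality therefore gives $\|v\|_{2Q}\le C_\varepsilon$. Apply Harnack's inequality to compare $\frac32Q$ with one earlier and one later subcylinder of $2Q$. This gives $|v|\le C_\varepsilon$ on $\frac32Q$.

By (S1), the function $h=\eta/u$ satisfies $[h]_{C^\gamma}\le C_\varepsilon$. Since $\eta\nabla v=h\nabla u$, the left side is at most $C_\varepsilon\alpha(Q,B)D$. Young's inequality finishes the proof. ∎

Let $\hat y=(x,\varphi(y),t)$. Cover $\Omega$ by Whitney cubes $Q_j$ of radii $r_j$, such that the cubes $2Q_j\subset\Omega$ have bounded overlap and $\delta\approx r_j$ on $2Q_j$. Let $\eta_j\in C_c^\infty(Q_j)$ be an associated nonnegative partition of unity. Let $y_j$ be the $y$-coordinate of the center of $Q_j$. For a large constant $N=N(n,\Lambda,L)$, put
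$$Q_j^*=Q_{Nr_j}(\hat y_j),\qquad B_j=\bar A_{Q_j^*},\qquad\kappa_j=\alpha(Q_j^*)+\beta(y_j,Nr_j).$$
Then $\kappa_j\le C$, and $\alpha(Q_j,B_j)\le C\kappa_j$ by Lemma 1. The divergence of a matrix field is taken row by row.

**Lemma 4.** *There are a smooth function $\Psi$ on $\Omega$, a smooth skew-symmetric matrix field $S$ on $\Omega$, and vectors $\xi_j$ with $|\xi_j|\le C$, such that $\psi=\partial_\lambda\Psi$ satisfies*
$$\psi\approx\delta,\qquad|\Psi|\le C\delta^2,\qquad|\nabla\Psi|+|S|\le C\delta,$$
$$|\partial_t\Psi|+|\nabla\psi-\xi_j|+|B_j^T\xi_j-e-\operatorname{div}S|\le C\kappa_j\quad\text{on }Q_j. \tag{4.2}$$

*Proof.* Let $P_r$ be a parabolic mollifier in $y$ with a smooth, even, nonnegative kernel supported in $\Delta_r(0)$. Let $\{\phi_i\}$ be a smooth parabolic Whitney partition of unity of the half-space $\{(y,r):r>0\}$, and choose $(y_i',r_i')\in\operatorname{supp}\phi_i$. Define
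$$\mathbf B_r(y)=\sum_i\phi_i(y,r)\,\bar A_{Q_{r_i'}(\hat y_i')}, \tag{4.3}$$
$$\varphi_r=P_r\varphi,\qquad\nu_r=(-\nabla_x\varphi_r,1),\qquad a_r=\mathbf B_r\nu_r\cdot\nu_r,\qquad b_r=\frac{\mathbf B_r^T\nu_r}{a_r},\qquad\sigma_r=\frac{\lambda-\varphi_r}{r\sqrt{a_r}}.$$
Note that $1/(2\Lambda)\le a_r\le C$.

Put $N_0=2L\sqrt{2\Lambda}$. Choose a smooth nondecreasing $\Theta$ that vanishes on $(-\infty,N_0]$, is constant on $[2N_0,\infty)$, and satisfies $\int\Theta'(\sigma)\sigma^{-2}d\sigma=1$. Set
$$\Psi=\int_0^\infty r\,\Theta(\sigma_r)\,dr,\qquad S=\int_0^\infty\sqrt{a_r}\,\Theta'(\sigma_r)\,(b_r\otimes e-e\otimes b_r)\,dr .$$
Then $\psi=\int_0^\infty a_r^{-1/2}\Theta'(\sigma_r)\,dr$.

Since $|\varphi_r-\varphi|\le Lr$, we have $\Theta(\sigma_r)=0$ for $r>\delta/L$, and $\Theta'(\sigma_r)=0$ unless $r\approx\delta$. This gives the upper bounds for $\psi,\Psi,\nabla\Psi$ and $S$. As $r$ increases, $\sigma_r$ crosses $[N_0,2N_0]$ with $|\partial_r\sigma_r|\le C/\delta$. Hence $\psi\ge c\delta$.

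Fix $j$, and let $\ell$ attain the infimum in $\beta(y_j,Nr_j)$. Then $|\nabla\ell|\le CL$. Put
$$\nu=(-\nabla_x\ell,1),\qquad a=B_j\nu\cdot\nu,\qquad\xi_j=\nu/a,\qquad b=B_j^T\xi_j .$$
Let $z\in Q_j$ and $r\approx r_j$. By Lemma 1(b) and $P_r\ell=\ell$, the quantities $\mathbf B_r-B_j$, $(\varphi_r-\ell)/r$ and $\nu_r-\nu$ are $O(\kappa_j)$. So are their images under $r\nabla_x$ and $r^2\partial_t$. Therefore
$$r^2\partial_t\sigma_r=O(\kappa_j),\qquad r\nabla\sigma_r=\frac{\nu}{\sqrt a}+O(\kappa_j),\qquad\sigma_r=\frac{c_z}r+O(\kappa_j),$$
where $c_z=(\lambda-\varphi_{\delta/(2L)}(y))/\sqrt a\approx\delta$ does not depend on $r$.

The first relation gives $\partial_t\Psi=O(\kappa_j)$. Since $\int_0^\infty\Theta''(c_z/r)\,dr/r=1$, the other two give
$$\nabla\psi=\xi_j+O(\kappa_j),\qquad\operatorname{div}S=(b\otimes e-e\otimes b)\nu+O(\kappa_j).$$
Finally $(b\otimes e-e\otimes b)\nu=b-e$, because $e\cdot\nu=b\cdot\nu=1$. ∎

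For a cube $\Delta$ of radius $R$, define
$$M_s(\Delta)=\frac1{|\Delta|}\int_0^R\!\!\int_\Delta\alpha(Q_r(\hat y+se))^2\,dy\,\frac{dr}r .$$

**Proposition 5.** *Let $\Delta=\Delta_R(y_0)$ with $y_0=(x_0,t_0)$, and let $K\ge1$. Suppose that*
$$t(z)\ge t_0+5R^2,\qquad\delta(z)-s\ge R/K,\qquad\operatorname{dist}(z,\hat y_0+se)\le KR.$$
*Then for every Borel set $F\subset\Delta$ of positive measure,*
$$\omega_s^z(F)\ge\exp\Big(-C_K\big(1+M_s(3\Delta)\big)\frac{|\Delta|}{|F|}\Big).$$

*Proof.* Normalize $s=0$, $R=1$ and $\hat y_0=0$. We may assume that $M:=M_0(3\Delta)$ is finite. We first show that every solution $u\ge1$ in a neighborhood of $\overline\Omega$ satisfies
$$\int_\Delta\log u(\hat y)\,dy\le C_K(1+M)+C\log u(z). \tag{4.4}$$

Let $\chi=\chi_1(y)\chi_2(\lambda)$ be smooth with values in $[0,1]$. Here $\chi_1=1$ on $\Delta$ and $\operatorname{supp}\chi_1\subset2\Delta$, while $\chi_2=1$ for $\lambda\le3L$ and $\chi_2=0$ for $\lambda\ge4L$. Put
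$$\zeta=\chi^2,\qquad v=\log u\ge0,\qquad \mathcal I=\int_\Omega\zeta\delta|\nabla v|^2<\infty .$$
By Lemma 1(a) and (1.2), the sum of $\kappa_j^2|Q_j|/r_j$ over the cubes meeting $\operatorname{supp}\zeta$ is at most $C(1+M)$.

Call a quantity *negligible* if, for every $\varepsilon>0$, its absolute value is at most $\varepsilon\mathcal I+C_\varepsilon(1+M)$. By Cauchy–Schwarz,
$$\sum_j\kappa_j\int_{Q_j}\zeta|\nabla v|\quad\text{and}\quad\int_\Omega\delta\chi|\nabla v|\quad\text{are negligible.} \tag{4.5}$$

Extend $\Psi$ and $S$ by zero outside $\Omega$. By Lemma 4, $\psi$ and $S$ are locally Lipschitz in $X$, and $\Psi$ is locally Lipschitz in $t$. After mollifying, we may test (4.1) with $\zeta\psi=\partial_\lambda(\zeta\Psi)-\Psi\partial_\lambda\zeta$. This gives
$$c\,\mathcal I\le\int A\nabla v\cdot\nabla(\zeta\psi)+\int\partial_\lambda v\,\partial_t(\zeta\Psi)+\int v\,\partial_t(\Psi\partial_\lambda\zeta). \tag{4.6}$$
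By (4.2) and (4.5), the second integral is negligible. Up to negligible terms, the first equals
$$\int_\Omega\zeta\,\partial_\lambda v+\int_\Omega\zeta\operatorname{div}S\cdot\nabla v+\sum_j\xi_j\cdot\int\eta_j\zeta(A-B_j)\nabla v. \tag{4.7}$$

Since $S$ is skew-symmetric, $\int\operatorname{div}(\zeta S)\cdot\nabla v=0$. So the middle term of (4.7) is bounded by $C\int\delta\chi|\nabla v|$, which is negligible.

The sum in (4.7) is also negligible. If $\inf_{2Q_j}\chi<r_j$, then $\zeta\le C\delta\chi$ on $Q_j$, and (4.5) applies. Otherwise $\zeta$ is comparable to a constant $\zeta_j$ on $2Q_j$, and $\eta_j\zeta/\zeta_j$ is $C/r_j$-Lipschitz. Lemma 3 then bounds the $j$th term by
$$C\varepsilon\int_{2Q_j}\zeta\delta|\nabla v|^2+C_\varepsilon\kappa_j^2|Q_j|/r_j,$$
and these bounds sum to a negligible quantity.

For the first term of (4.7), integration in $\lambda$ gives
$$\int_\Omega\zeta\,\partial_\lambda v=-\int\chi_1(y)^2v(\hat y)\,dy-\int_\Omega v\,\partial_\lambda\zeta .$$
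On the support of $\partial_\lambda\zeta$ we have $\delta\ge L$ and $t\le4$. Harnack's inequality gives $0\le v\le\log u(z)+C_K$ there. This controls both $\int v\,\partial_\lambda\zeta$ and the last integral in (4.6). Taking $\varepsilon$ small proves (4.4).

By inner regularity we may assume that $F$ is compact. Take $f\in C_c$ with $1_F\le f\le1$, and $\tau>0$. Apply (4.4) to $u=1+\tau\int f\,d\omega_{s'}$ with $s'<0$. Let $s'\uparrow0$, and then let $f\downarrow1_F$. We obtain
$$|F|\log(1+\tau)\le C_K(1+M)+C\log\big(1+\tau\,\omega^z(F)\big).$$
Letting $\tau\to\infty$ shows that $\omega^z(F)>0$. Now choose $\tau=1/\omega^z(F)$. ∎

## 5. Proof of Theorem A

The next lemma is in the spirit of Bennewitz and Lewis [BL]. It applies to parabolic cubes in either $\mathbb R^{n+1}$ or $\mathbb R^{n+2}$.

**Lemma 6.** *There is $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. Let $\mu$ be a finite Borel measure on $2Q_0$. Suppose that*
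$$\mu(Q)\le C_1\,\mu(4Q\setminus E)+\varepsilon_0\,\mu(4Q) \tag{5.1}$$
*whenever $4Q\subset2Q_0$, $E$ is open and $|E\cap4Q|\le|Q|/8$. Then $\mu$ has a density $k$ on $Q_0$, and $\langle k^q\rangle_{Q_0}^{1/q}\le C\mu(2Q_0)/|Q_0|$. Here $q>1$ and $C$ depend only on $n$ and $C_1$.*

*Proof.* For a bounded open set $E$, put $E^*=\{\mathcal M1_E>\eta\}$. This open set contains $E$ and satisfies $|E^*|\le C_\eta|E|$. It lies within distance $C_\eta|E|^{1/D}$ of $E$, where $D$ is the homogeneous dimension.

Cover $E^*$ by Whitney cubes $Q$ such that the cubes $4Q\subset E^*$ have bounded overlap. A fixed dilate of each $Q$ meets the complement of $E^*$. So $|E\cap4Q|\le|Q|/8$ if $\eta=\eta(n)$ is small. If $E^*\subset2Q_0$, summing (5.1) gives
$$\mu(E^*)\le CC_1\,\mu(E^*\setminus E)+C\varepsilon_0\,\mu(E^*).$$
For small $\varepsilon_0$, this yields $\mu(E)\le(1-c)\mu(E^*)$.

Starting from $E\subset Q_0$, we can repeat the operation $E\mapsto E^*$ at least $c\log(|Q_0|/|E|)-C$ times without leaving $2Q_0$. Thus
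$$\mu(E)\le C(|E|/|Q_0|)^\vartheta\mu(2Q_0)$$
for some $\vartheta\in(0,1)$. By outer regularity this holds for all Borel sets $E\subset Q_0$. Hence $\mu$ has a density on $Q_0$, with the corresponding bound in weak $L^{1/(1-\vartheta)}$. Take $1<q<1/(1-\vartheta)$. ∎

*Proof of Theorem A.* Fix $z$. Since $\omega_s^z$ depends weakly continuously on $s$, we may define a measure in the variables $(y,s)$ by
$$\mu(E)=\int_{-\infty}^{\delta(z)}\omega_s^z(E_s)\,ds,\qquad E_s=\{y:(y,s)\in E\}.$$
We verify (5.1). Let $Q=\Delta_r(x_1,t_1)\times(s_1-r,s_1+r)$ satisfy $4Q\subset\{s<\delta(z)\}$, and let $|E\cap4Q|\le|Q|/8$. Put
$$\Delta^-=\Delta_r(x_1,t_1-6r^2),\qquad J=(s_1-4r,s_1-2r).$$
Then $\Delta^-\times J\subset4Q$.

The map $(y,s)\mapsto\hat y+se$ is bi-Lipschitz and preserves measure. Theorem 2 therefore gives $\int_JM_s(3\Delta^-)\,ds\le C|J|$. By Chebyshev's inequality, there is a set $J'\subset J$ with $|J'|\ge|J|/2$ such that
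$$M_s(3\Delta^-)\le4C,\qquad|\Delta^-\setminus E_s|\ge|\Delta^-|/2\qquad(s\in J').$$
By Proposition 5, $\omega_s^w(\Delta^-\setminus E_s)\ge c$ whenever $s\in J'$ and $w=\hat y+s'e$ with $(y,s')\in Q$. Now (2.1) gives
$$\omega_s^z(\Delta^-\setminus E_s)\ge c\,\omega_{s'}^z(\Delta_r(x_1,t_1))\qquad(s\in J',\ |s'-s_1|<r).$$
Integrating in $s$ and $s'$ yields $\mu(Q)\le C\mu(4Q\setminus E)$.

By Lemma 6, $\mu$ has a density $k^z$ satisfying the inequality in part 2. Testing against a countable dense family in $C_c(\mathbb R^{n+1})$ shows that $d\omega_s^z=k^z(y,s)\,dy$ for almost every $s<\delta(z)$.

Discard the exceptional levels for a countable dense set of poles. By Harnack's inequality, $\omega_s^z\ll\omega_s^{z'}$ whenever $z,z'\in\Omega_s$ and $t(z')>t(z)$. So at each remaining level, $\omega_s^z\ll dy$ for all $z\in\Omega_s$.

Conversely, Theorem 2 and Fubini's theorem show that, for almost every $s$, $M_s(\Delta)$ is finite for all $\Delta$. Fix such an $s$. Let $z\in\Omega_s$, and let $F\subset\{t<t(z)\}$ have positive measure. Choose a cube $\Delta=\Delta_R(x_0,t_0)$ with $|F\cap\Delta|>0$ and $t_0+5R^2\le t(z)$. Proposition 5, with $K$ large enough, gives $\omega_s^z(F)>0$. ∎

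## 6. Proof of Theorem B

We first prove a criterion for a fixed boundary. Since $\alpha(Q)\le\|A-\langle A\rangle_Q\|_Q$, it is a condition of Dahlberg–Kenig–Pipher type in which the oscillation of $A$ is replaced by a smaller quantity.

**Theorem 7.** *If $\sup_\Delta M_0(\Delta)\le M$, the conclusions of Theorem B hold, with constants depending only on $n,\Lambda,L,M,p$.*

*Proof.* Let $\Delta=\Delta_r(x_1,t_1)$, let $z\in\Omega\setminus T(4\Delta)$, and let $|E\cap4\Delta|\le|\Delta|/8$. Let $u_1$ and $u_2$ be the solutions with continuous data
$$1_\Delta\le f_1\le1_{\frac32\Delta},\qquad 1_{3\Delta}\le f_2\le1_{4\Delta}.$$
Put $u_3(w)=\omega^w(4\Delta\setminus E)$.

Let $\varepsilon>0$ be small and let $w\in\Omega\cap\partial T(2\Delta)$. If $\delta(w)\ge\varepsilon r$, Proposition 5 applied to $\Delta_r(x_1,t_1-9r^2)$ gives $u_3(w)\ge c_\varepsilon$. If $\delta(w)<\varepsilon r$, then (S2) gives $u_1(w)\le C\varepsilon^\gamma$ and $u_2(w)\ge\frac12$. By the maximum principle in $\Omega\setminus\overline{T(2\Delta)}$,
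$$u_1(z)\le C_\varepsilon u_3(z)+C\varepsilon^\gamma u_2(z).$$
For small $\varepsilon$ this is (5.1) for $\mu=\omega^z$. Lemma 6 gives absolute continuity and (1.3).

Now let $z\in W(y_0,r_0)$, and put $r=\delta(z)$ and $y=y(z)$. Cover $\Delta_r(y)$ by a bounded number of cubes of radius $r/2$. For $j\ge0$, cover $\Delta_{2^{j+1}r}(y)\setminus\Delta_{2^jr}(y)$ by a bounded number of cubes of radius $2^jr/8$ that meet this annulus. Estimate (1.3) applies to all these cubes. By (S2), the cubes of the $j$th family satisfy $\omega^z(2\Delta)\le C2^{-j\gamma}$. Hölder's inequality gives
$$|u(z)|\le C\big(\mathcal M|f|^{q'}(y_0)\big)^{1/q'},$$
and the maximal theorem completes the proof. ∎

*Proof of Theorem B.* For $r\ge1$ and every $s\in\mathbb R$, periodicity and Lemma 1(a) give
$$\alpha(Q_r(\hat y))\le C\alpha(Q_{2r}(\hat y+se)).$$
Average the square of this inequality over $s\in(0,R)$ and apply Theorem 2. It follows that the scales $r\ge1$ contribute at most $C$ to $M_0(\Delta_R)$.

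For the $\lambda$-independent matrix $A^0(x,t)=A(x,\varphi(x,t),t)$, the same argument works at all scales. By Lemma 1(c),
$$\alpha_A(Q_r(\hat y))\le C\alpha_{A^0}(Q_r(\hat y))+C\min\big(1,\theta((1+L)r)\big).$$
By (P), the scales $r<1$ also make a bounded contribution. Theorem 7 applies. ∎

## 7. Proof of Theorem C

The change of variables $\lambda\mapsto\lambda-\varphi(x)$ preserves all the hypotheses, so we take $\varphi=0$.

Let $\dot E$ be the energy space on $\Omega$, with norm $\|\nabla u\|_2+\|D_t^{1/2}u\|_2$, and let $\dot E_0$ be the closure of $C_c^\infty(\Omega)$ in it. Put
$$\mathfrak a(u,w)=\int_\Omega A\nabla u\cdot\nabla w+\langle\partial_tu,w\rangle .$$
An energy solution is a function $u\in\dot E$ with $\mathfrak a(u,w)=0$ for all $w\in\dot E_0$. It has Neumann data $g$ if $\mathfrak a(u,w)=\langle g,w|_{\lambda=0}\rangle$ for all $w\in\dot E$. The Dirichlet and Neumann problems are well posed in this class [AEN2].

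Let $\Delta_j$ be the projection of $Q_j$ to the boundary. For a sequence $c=(c_j)$, put $\mathcal A(c)=(\sum_jc_j^21_{\Delta_j})^{1/2}$. Define
$$\mathcal Sv=\mathcal A\big((r_j\|\nabla v\|_{Q_j})_j\big),\qquad\mathcal Th=\sum_jr_j\|h\|_{L^\infty(Q_j)}1_{\Delta_j}.$$
We use three known results, whose constants depend only on the constants in their hypotheses.

**(F1) Duality** ([KP1], [U]; see [DPU, §3]). Suppose the $L^{p'}$ Dirichlet estimate holds for $H^*=-\partial_t-\operatorname{div}A^T\nabla$. Then every energy solution satisfies
$$\|\widetilde N\nabla u\|_p\le C\sup_h\Big|\int h\cdot\nabla u\Big|.$$
The supremum is over bounded vector fields $h$ with compact support in $\Omega$ such that $\|\mathcal Th\|_{p'}+\|\mathcal Sv\|_{p'}\le1$, where $v\in\dot E_0$ solves $H^*v=\operatorname{div}h$. The references use $L^1$ averages in $\widetilde N$. For gradients of solutions this is equivalent, by the interior reverse Hölder inequality.

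**(F2)** ([CS, Theorem 1.1]; also [KS] combined with [LN]). If $A$ is symmetric, is independent of $t$ and satisfies (P), then the $L^2$ Dirichlet estimate holds for $H$ and $H^*$.

**(F3)** ([CNS, N1, AEN2]). Let $A^0=A^0(x)$ be real, symmetric and elliptic. The Dirichlet data $f$ and Neumann data $g^0$ of any energy solution satisfy $\|f\|_{1,2}\approx\|g^0\|_2$, and either side is finite if the other is. The adjoint energy solution $V$ with Dirichlet data $\phi\in C_c^\infty$ satisfies
$$\sup_{\lambda>0}\|V(\lambda)\|_2^2+\int_\Omega\lambda|\nabla V|^2\le C\|\phi\|_2^2 .$$

### The regularity problem

We prove the estimate for every $p\in(1,\infty)$ for which the $L^{p'}$ Dirichlet estimate holds for $H^*$. Hypothesis (P) is invariant under transposition and time reversal. So Theorem B then gives part 1, and (F2) gives the first assertion of part 2.

Define $\kappa_j$ using the operator $H^*$. Let $B_j$ and $\mathbf B=\mathbf B_\lambda(y)$ now denote the transposes of the matrices constructed for $H^*$ in Section 4. By Section 6, $(\kappa_j)$ is a Carleson sequence. By Lemma 1(b), on $Q_j$ the matrix $\mathbf B-B_j$ and all its derivatives, scaled parabolically by $r_j$, are $O(\kappa_j)$.

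Put $f_\lambda=P_\lambda f$ and $\xi=(\nabla_xf_\lambda,\xi_\perp)$, where $\xi_\perp$ is determined by $\mathbf B\xi\cdot e=0$. Let $\xi_j$ be the value of $\xi$ at the center of $Q_j$. Set
$$\Psi=\lambda f_\lambda+\tfrac12\lambda^2\xi_\perp,\qquad F=\partial_\lambda\Psi,\qquad S=\lambda(\mathbf B\xi\otimes e-e\otimes\mathbf B\xi).$$
Let $m_j=\sup_{Q_j}|\nabla_xf_\lambda|$ and $\mathcal E_j=d_j+\kappa_jm_j$, where
$$d_j=\sup_{Q_j}\big(|\partial_\lambda f_\lambda|+\lambda|\nabla^2f_\lambda|+\lambda|\partial_tf_\lambda|+\lambda^2|\nabla^3f_\lambda|+\lambda^2|\nabla\partial_tf_\lambda|\big).$$
The product rule gives
$$|\nabla F-\xi_j|+|\operatorname{div}S-B_j\xi_j|+|\partial_t\Psi|\le C\mathcal E_j\quad\text{on }Q_j. \tag{7.1}$$

Each term in $d_j$ has the form $\lambda^{-1}K_\lambda*f$, where $K\in C_c^\infty$ annihilates affine functions of $x$. Parabolic Littlewood–Paley theory gives $\|\mathcal A(d)\|_p\le C\|f\|_{1,p}$. Also $m_j\le C\mathcal M(\nabla_xf)$ on $\Delta_j$. Carleson's embedding theorem in tent spaces [CV] therefore yields
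$$\|\mathcal A(\mathcal E)\|_p\le C\|f\|_{1,p}. \tag{7.2}$$

At height $\lambda$, the $L^2(dy)$ norms of $\nabla F$, $\partial_t\Psi$, $\operatorname{div}S$, $(F-f_\lambda)/\lambda$ and $\lambda\partial_tF$ are at most $C_f(1+\lambda)^{-2}$. Hence $\partial_t\Psi$ and $\operatorname{div}S$ lie in $L^2(\Omega)$. By interpolation in time, $F$ belongs to $\dot E$ and has trace $f$.

Let $h,v$ be as in (F1). Since $u-F\in\dot E_0$ and $\mathfrak a(u,v)=0$,
$$\int h\cdot\nabla u=\int h\cdot\nabla F+\mathfrak a(F,v).$$
The identities $\langle\partial_tF,v\rangle=-\int\partial_t\Psi\,\partial_\lambda v$ and $\int\operatorname{div}S\cdot\nabla v=0$ hold for test functions, and so for $v\in\dot E_0$. By (7.1),
$$\mathfrak a(F,v)=\sum_j\xi_j\cdot\int\eta_j(A-B_j)^T\nabla v+O\Big(\sum_j|Q_j|\,\mathcal E_j\|\nabla v\|_{Q_j}\Big).$$

By (S3), in $Q_j$ the function $v$ differs from an adjoint solution by some $w$ with $\|\nabla w\|_{Q_j}\le\Lambda\|h\|_{Q_j}$. By the definition of $\alpha$, the $j$th term of the first sum is therefore at most
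$$Cm_j|Q_j|\big(\kappa_j\|\nabla v\|_{Q_j}+\|h\|_{Q_j}\big).$$
Since $|Q_j|\approx r_j|\Delta_j|$, we conclude from (7.2) that
$$\Big|\int h\cdot\nabla u\Big|\le C\int\Big(\mathcal A(\mathcal E)\,\mathcal Sv+\big(\mathcal A(\mathcal E)+\mathcal M(\nabla_xf)\big)\mathcal Th\Big)dy\le C\|f\|_{1,p}.$$
By (F1), this proves the regularity estimate. For $p=2$ it extends by density to all energy solutions with $\|f\|_{1,2}<\infty$.

### The Neumann problem

Let $A$ be symmetric and independent of $t$. Let $u$ have Neumann data $g\in C_c^\infty$ and trace $f$.

*Step 1: scales above the period.* Take the Fourier transform in $t$. For almost every $\tau$, the function $U=\hat u(\cdot,\tau)$ lies in $H^1(\mathbb R^{n+1}_+)$ and satisfies
$$i\tau\int U\bar w+\mathfrak b(U,w)=\int_{\lambda=0}\hat g\,\bar w\quad(w\in H^1),\qquad\mathfrak b(U,w):=\int A\nabla U\cdot\nabla\bar w .$$
The choice $w=U$ gives $|\tau|\|U\|_2^2+\|\nabla U\|_2^2\le C\|\hat g\|_2\|\hat f\|_2$.

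Put $Y=|\tau|\,\|U\|_2\|\nabla U\|_2$. The trace inequality gives $|\tau|\sup_\lambda\|U(\cdot,\lambda)\|_2^2\le2Y$. Hence
$$Y\le C|\tau|^{1/2}\|\hat g\|_2\|\hat f\|_2\le C\|\hat g\|_2Y^{1/2},$$
and so $Y\le C\|\hat g\|_2^2$.

Following [KS], take next $w=U(\cdot+e)-U$. By periodicity and symmetry,
$$\int_{0<\lambda<1}A\nabla U\cdot\nabla\bar U=\mathfrak b(U,U)-\mathfrak b(U+w,U+w)\le2|\mathfrak b(U,w)|.$$
We have $\|w\|_2\le\|\nabla U\|_2$ and $\|w(\cdot,0)\|_2\le\|\nabla U\|_{L^2(0<\lambda<1)}$. So the right side is at most $2\|\hat g\|_2\|\nabla U\|_{L^2(0<\lambda<1)}+2Y$. Absorbing the gradient and integrating in $\tau$, we obtain
$$\int_{0<\lambda<1}|\nabla u|^2+\sup_{\lambda>0}\|D_t^{1/2}u(\lambda)\|_2^2\le C\|g\|_2^2 . \tag{7.3}$$

*Step 2: scales below the period.* Let $A^0(x)=A(x,0)$, with form $\mathfrak a^0$. Let $g^0$ be the Neumann data of the $A^0$-solution with trace $f$, and let $V,\phi$ be as in (F3). Then $\langle g^0,\phi\rangle=\mathfrak a^0(u,V)$ and $\langle g,\phi\rangle=\mathfrak a(u,V)$. Use the subscript $\rho$ for the restriction of a form to $\{\lambda>\rho\}$. We have
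$$\langle g^0-g,\phi\rangle=\int_{0<\lambda<\rho}(A^0-A)\nabla u\cdot\nabla V+\mathfrak a^0_\rho(u,V)-\mathfrak a_\rho(u,V).$$

In the second term we may replace $u$ by the $A^0$-solution in $\{\lambda>\rho\}$ with the same trace. By (F3), this term is at most $C\|u(\rho)\|_{1,2}\|\phi\|_2$. For the third term, test the equation for $u$ with $V$ times a cutoff in $\lambda$. This shows that, for almost every $\rho$,
$$\mathfrak a_\rho(u,V)=-\int_{\lambda=\rho}(e\cdot A\nabla u)\,V\,dy .$$
Fix $\rho_0\le1/2$ and average over $\rho\in(\rho_0/2,\rho_0)$. By (7.3) and (F3),
$$\|f\|_{1,2}\le C\|g^0\|_2\le C\rho_0^{-1/2}\|g\|_2+C\Big(\int_{0<\lambda<\rho_0}\frac{|A-A^0|^2}\lambda|\nabla u|^2\Big)^{1/2}. \tag{7.4}$$

Suppose first that $A=A^0$ for all sufficiently small $\lambda>0$. Then the right side of (7.4) is finite, and so is $\|f\|_{1,2}$. Decompose dyadically in $\lambda$ and use the regularity estimate. The last term of (7.4) is at most
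$$C\Big(\int_0^{2\rho_0}\theta(\rho)^2\frac{d\rho}\rho\Big)^{1/2}\|\widetilde N\nabla u\|_2\le\tfrac12\|f\|_{1,2},$$
provided $\rho_0$ is small in terms of $n,\Lambda,\theta$. Hence $\|\widetilde N\nabla u\|_2\le C\|f\|_{1,2}\le C\|g\|_2$.

In general, apply this result to $A(x,\pi_k(\lambda))$. Here the functions $\pi_k$ are 2-Lipschitz, satisfy $\pi_k(\lambda+1)=\pi_k(\lambda)+1$, vanish on $[0,1/k]$, and converge uniformly to the identity. These matrices satisfy (P) with modulus $\theta(2\,\cdot)$ and converge uniformly to $A$. The corresponding energy solutions converge in $\dot E$, and Fatou's lemma completes the proof of Theorem C. ∎
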